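\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\name}{name}
\DeclareMathOperator{\LA}{LA}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Wait-Free Renaming\\ and the Clock with Overlapping Windows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that $k$ asynchronous, crash-prone processes can choose distinct names in the optimal range $\{1,\dots,2k-1\}$ in $O(\log k)$ rounds of storing and collecting, and that no finite range can be reached in $o(\log k)$ rounds. Previous algorithms for the optimal range took at least linearly many rounds. The algorithm is based on rounding approximate arrival times.
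\end{abstract}

\section{Introduction}
\label{sec:intro}

In the \emph{renaming} problem, asynchronous processes start with distinct identifiers from an unbounded set and must choose distinct names from a small one, even though some of them may crash. The problem was introduced by Attiya, Bar-Noy, Dolev, Peleg, and Reischuk~\cite{ABDPR90}, who proved that $n$ processes exchanging messages can make do with $n+t$ names if at most $t<n/2$ of them crash. It has been a standard benchmark for fault-tolerant coordination ever since, as it is solvable in models where consensus is not~\cite{FLP85}.

In shared memory, one asks for \emph{wait-free} algorithms, which tolerate any number of crashes. An algorithm is \emph{adaptive} if the range of names depends only on the number $k$ of processes that take part, which is not known in advance. The best adaptive range is $\{1,\dots,2k-1\}$: An algorithm that saved one name for some value of $k$, while keeping this range for the smaller values, would solve set agreement~\cite{GMRT09}, which is impossible~\cite{HS99}; see also~\cite{AP16}. Castañeda and Rajsbaum~\cite{CR10,CR12} showed that, even when $k$ is known, $2k-1$ names are necessary if and only if $k$ is a prime power.

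Much less is known about the \emph{time} needed to reach this range. A common measure counts \emph{rounds}, in each of which a process stores a value and then collects the values stored by everyone. A round costs two round trips in a message-passing system~\cite{ABD95}. One may also count atomic snapshots, which are stronger than collects. A single snapshot yields $k(k+1)/2$ names, by an idea of Bar-Noy and Dolev~\cite{BD89}. In 1993, Borowsky and Gafni~\cite{BG93} reached $2k-1$ names with $O(k)$ immediate snapshots, and a recursive variant due to Gafni and Rajsbaum~\cite{GR10} takes a number of rounds linear in the number of processes. To the best of our knowledge, no sublinear bound was known for $2k-1$ names in any of these measures. Likewise, we know of no sublinear bound on the time of deterministic $(n+t)$-renaming in message passing when $t$ is proportional to $n$. The construction in~\cite{AKS20} takes $O(n\log n)$ round trips for $2n-1$ names, and the polylogarithmic algorithm of Alistarh, Gelashvili, and Vladu~\cite{AGV15} is randomised.

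The same barrier appears if one counts individual reads and writes, with identifiers in $\{1,\dots,N\}$. For $2k-1$ names, Attiya and Fouren~\cite{AF01} use $O(N)$ steps, Afek and Merritt~\cite{AM99} use $O(k^2)$ steps, and Chlebus and Kowalski~\cite{CK08} use $O(k)$ steps when $k$ is known. Linearly many steps are necessary if $N$ is unbounded~\cite{CK08,AACGG14}. For polynomial $N$, a polylogarithmic number of steps was achieved in~\cite{CK08} by means of expanders, but only with $Ck$ names for a large constant $C$.

In contrast, \emph{synchronous} renaming is known to be fast. Chaudhuri, Herlihy, and Tuttle~\cite{CHT99} proved that it takes $\Theta(\log n)$ rounds for comparison-based algorithms. Okun~\cite{Okun10} obtained a logarithmic algorithm by running approximate agreement on the ranks of the identifiers, and this approach was refined by Alistarh, Attiya, Guerraoui, and Travers~\cite{AAGT12}. It relies on every surviving process being heard by all others from the start. In an asynchronous system, a process may turn up after some of the others have already chosen their names.

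\paragraph{Contributions}
We determine the round complexity of wait-free renaming: It is $\Theta(\log k)$, for the optimal range and for every larger finite range. The upper bound is an exponential improvement, and it carries over to the other measures above. We obtain $2k-1$ names with $O(\log k)$ snapshots, $n+t$ names in $O(\log(t+2))$ time in message passing, and $2k-1$ names in polylogarithmically many reads and writes when $N$ is polynomial in $k$. Our lower bound concerns collects only. We leave open whether these three further bounds are tight.

The algorithm lets the processes agree approximately on a real-valued \emph{arrival time} for each of them, in such a way that unseen processes are always late. The main step is a rounding rule that turns these times into distinct names. The rule loses nothing in the size of the range, and it tolerates errors that are inverse polynomial in $k$. Since approximate agreement halves the error in each round, logarithmically many rounds are enough.

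Several ingredients are known. We use the classifier technique for lattice agreement of Attiya, Herlihy, and Rachman~\cite{AHR95,AR98}, and averaging rules for approximate agreement~\cite{DLPSW86,CFN16}. Our thresholds play the role of the stretched ranks in~\cite{Okun10}, and selecting items through cumulative weights is familiar from systematic sampling~\cite{Madow49}. The lower bound adapts the order-equivalence argument of~\cite{CHT99} to a memory in which the values of crashed processes remain visible.

\section{Overview of results and techniques}
\label{sec:overview}

We write $[m]=\{1,\dots,m\}$, and logarithms are in base $2$ unless stated otherwise. Rounds and snapshot rounds are defined in Section~\ref{sec:prelim}. All algorithms are deterministic. Our main result is the following.

\begin{thm}
\label{thm:main}
\leavevmode
\begin{enumerate}
\item[(i)] There is a wait-free renaming algorithm such that, in every execution with $k$ participants, all names lie in $[2k-1]$ and each process decides within $12\lceil\log k\rceil+8$ rounds. With snapshot rounds, $4\lceil\log k\rceil+6$ rounds suffice. The algorithm does not know $k$.
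\item[(ii)] Let $k\geq 2$. If a renaming algorithm for identifiers in $\N$ uses only finitely many names over all executions with at most $k$ participants, then in one of these executions some process completes $\lfloor\log_5(k-1)\rfloor$ rounds without deciding.
\end{enumerate}
\end{thm}

The same method applies to the original model of~\cite{ABDPR90}, and to read/write registers.

\begin{thm}
\label{thm:mp}
In an asynchronous message-passing system of $n$ processes with at most $t<n/2$ crashes, renaming into $[n+t]$ can be solved in $O(\log(t+2))$ time and with $O(n^2\log(t+2))$ messages.
\end{thm}

\begin{thm}
\label{thm:registers}
For identifiers in a known range $[N]$, there is a wait-free algorithm using read/write registers such that, in every execution with $k$ participants, all names lie in $[2k-1]$ and each process takes $O(\log(k+1)\log^3N)$ steps.
\end{thm}

If the processes could agree on the order in which they arrived, each could take its rank as its name. They cannot, but they can agree on real numbers up to a small error. This suggests a first goal:
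\begin{center}
\emph{``Agree approximately on when everyone arrived.''}
\end{center}
Sorting by approximate times is not safe, since two processes may resolve a near tie in different ways. We need a rule that is stable under small errors and spends at most one extra name per process:
\begin{center}
\emph{``Round arrival times to names, counting each process at most twice.''}
\end{center}

\paragraph{Organisation of the paper}
Sections~\ref{subsec:records} and~\ref{subsec:windows} state the results that achieve these two goals, and Section~\ref{subsec:sliding} states the lower bound and derives Theorem~\ref{thm:main}. After the preliminaries in Section~\ref{sec:prelim}, the three results are proved in Sections~\ref{sec:records}, \ref{sec:windows}, and~\ref{sec:lower}, respectively. Theorems~\ref{thm:mp} and~\ref{thm:registers} are proved in Section~\ref{sec:models}.

\subsection{Coherent records}
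\label{subsec:records}

We identify a process with its identifier. The processes first obtain \emph{views}: sets of participants that form a chain $\cV$ under inclusion. Think of each view $V$ as a period during which exactly the members of $V$ were present. The processes then agree approximately on the duration $z(V)$ of each period. A process only keeps track of the periods up to some view that contains it.

\begin{defn}
\label{defn:coherent}
Let $\cV$ be a finite chain of nonempty finite subsets of $\N$. A \emph{record} of $p\in\N$ consists of a set $T_p\in\cV$ containing $p$ and a function $z_p:\{V\in\cV:V\subseteq T_p\}\to[0,1]$. A family of records, one for each $p$ in a set $P$, is \emph{coherent} if the following hold for all $p,q\in P$ with $T_p\subseteq T_q$:
\begin{enumerate}
\item[(C1)] $z_q(T_p)=1$;
\item[(C2)] $|z_p(V)-z_q(V)|\leq \frac{1}{16|T_p|^4}$ for each $V\in\cV$ with $V\subseteq T_p$.
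\end{enumerate}
\end{defn}

Condition (C2) is approximate agreement. Condition (C1) deals with late arrivals: Everyone who looks beyond $T_p$ agrees that a full period elapsed before any process outside $T_p$ turned up. We say that $p$ \emph{knows} its record if it knows $T_p$ and all pairs $(V,z_p(V))$ with $z_p(V)>0$. It need not know the rest of $\cV$.

\begin{prop}
\label{prop:records}
There is a wait-free algorithm such that, in every execution with $k$ participants, the processes that finish know a coherent family of records over a chain of sets of participants. Each process finishes within $12\lceil\log k\rceil+8$ rounds, or within $4\lceil\log k\rceil+6$ snapshot rounds.
\end{prop}

\subsection{Windows}
\label{subsec:windows}

The arrival time of a process is proportional to the total duration of the periods that it missed. We cover the time axis with overlapping \emph{windows}, and give each process a weight in $[0,1]$ in each window. The weights vary continuously with the arrival time. Each process has weight $1$ in some window and positive weight in at most two, while the earliest processes appear in one window only. Hence, the total weight is at most $2k-1$.

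Now lay the weights end to end, ordered by window and then by identifier. Each process owns a segment of length $1$, and it takes its name from the position of this segment on a ruler whose marks are slightly less than $1$ apart. By (C1), a process that $p$ has not seen cannot move the segment of $p$. By (C2), the remaining errors are too small to matter.

\begin{thm}
\label{thm:rounding}
There is a rule by which each process $p$ that knows its record computes a number $\name(p)\in\N$ such that, in every coherent family over a chain $\cV$, the names are pairwise distinct and
\[
\name(p)\leq 2|T_p|-\min_{V\in\cV}|V|.
\]
\end{thm}

\subsection{Sliding executions}
\label{subsec:sliding}

For the lower bound, we place the processes on a line and schedule them so that all processes completing a given round see the same pattern, centred at their own position. A collect cannot hide values that an earlier collect has seen. We therefore keep a supply of pending stores, and release them at both ends of the line to preserve the pattern. The number of active processes shrinks by a constant factor per round. Two neighbours that survive to the end are then given identifiers on which the algorithm behaves identically.

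\begin{prop}
\label{prop:lower}
Let $r\geq 0$. No renaming algorithm for identifiers in $\N$ uses finitely many names and decides within $r$ rounds in all executions with at most $5^r+1$ participants.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), run the algorithm of Proposition~\ref{prop:records} and apply the rule of Theorem~\ref{thm:rounding}, which requires no communication. The names are distinct. They are at most $2k-1$ because $|T_p|\leq k$ and the members of $\cV$ are nonempty. For (ii), apply Proposition~\ref{prop:lower} with $r=\lfloor\log_5(k-1)\rfloor$, noting that $5^r+1\leq k$.
\end{proof}

\section{Preliminaries}
\label{sec:prelim}

\subsection{Processes}
Finitely many processes run the same code, each with a distinct identifier in $\N=\{1,2,\dots\}$ as input. An adversary interleaves their steps and may stop any of them forever. The \emph{participants} of an execution are the processes that take at least one step. An algorithm is \emph{wait-free} if every process that keeps taking steps eventually finishes. It solves \emph{renaming} if each process that finishes decides on a name in $\N$, and no two processes decide on the same name.

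\subsection{Rounds}
Each process owns a register, which is initially empty. A \emph{store} appends a value to this register in one atomic step. A \emph{collect} reads all registers one at a time, in a fixed order common to all processes, and returns the set of values found. As usual in renaming, the positions of the registers are not available to the algorithm, since they could otherwise serve as names. A \emph{round} is a store followed by a collect.

The lower bound is proved in this model. Our algorithms only use the following property, which also makes sense when stores are not atomic.
\begin{enumerate}
\item[(P)] A collect returns every value whose store ended before the collect began, and only values whose store began before the collect ended.
\end{enumerate}
Our algorithms attach a \emph{tag} to each stored value, and in each round they discard the collected values whose tag differs from the one just stored.

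We speak of \emph{snapshot rounds} if each process receives its own value, and the sets returned in any two rounds with the same tag are comparable under inclusion. Atomic snapshots provide this guarantee. When using snapshot rounds, our algorithm gives the same tag to the $j$-th round of every process, and different tags to different values of $j$. It therefore also runs in the iterated snapshot and iterated immediate snapshot models.

\begin{lem}
\label{lem:common}
Consider a tag that each process uses at most once, and a nonempty set $Q$ of processes that complete a round (or a snapshot round) with this tag. Then the value of some $q\in Q$ is returned to all members of $Q$.
\end{lem}
\begin{proof}
For rounds, let $q$ be the member of $Q$ whose store ends first. All collects of members of $Q$ begin afterwards, so (P) applies. For snapshot rounds, let $q$ be a member of $Q$ that receives a smallest set.
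\end{proof}

\section{Coherent records}
\label{sec:records}

\subsection{Lattice agreement}
In \emph{lattice agreement}, each process $p$ has a nonempty finite set $A_p$ as input. It must output a set that contains $A_p$ and is contained in the union of all inputs, and any two outputs must be comparable under inclusion. We denote this operation by $\LA(A_p)$. One snapshot round solves it: Each process outputs the union of the inputs it receives.

For ordinary rounds we use the classifier technique of~\cite{AHR95,AR98}; see also~\cite{ZGK19} for its use in message passing. We include a proof, since we need a version that does not know the number of participants.

\begin{lem}
\label{lem:LA}
Let $b\geq 0$ be a known integer such that all inputs have more than $b$ elements, and let $b+h$ be the size of their union, which need not be known. Then lattice agreement can be solved in $4\lceil\log h\rceil+2$ rounds.
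\end{lem}
\begin{proof}
Define a binary tree whose nodes are intervals $(\alpha,\beta]$, with root $(b,\infty]$. Intervals of length $1$ are leaves. Any other node has the left child $(\alpha,\gamma]$ and the right child $(\gamma,\beta]$, where $\gamma=b+\max\{1,2(\alpha-b)\}$ if $\beta=\infty$, and $\gamma=(\alpha+\beta)/2$ otherwise. The length of each bounded node is a power of $2$.

A process enters the root holding its input. Upon entering an internal node $\nu$ holding a set $S$, it performs a round with tag $\nu$ in which it stores $S$, and it computes the union $U$ of the returned sets. If $|U|\leq\gamma$, it enters the left child, still holding $S$. Otherwise, it performs a second round with tag $\nu$ in which it stores $U$, and it enters the right child holding the union of the returned sets. At a leaf, it outputs the set it holds.

Let $S_\nu$ be the union of the sets with which processes enter $\nu$. By induction on time, every set stored with tag $\nu$ is contained in $S_\nu$. Hence, the set held by a process only grows, and $S_{\nu'}\subseteq S_\nu$ for each child $\nu'$ of $\nu$. Let $\lambda$ be the left child of $\nu$. We claim that
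\begin{enumerate}
\item[(a)] $|S_\lambda|\leq\gamma$, and
\item[(b)] each set entering the right child has more than $\gamma$ elements and contains $S_\lambda$.
\end{enumerate}
For (a), among the processes that go left, take the one whose store at $\nu$ ends last. By (P), its set $U$ contains $S_\lambda$, and $|U|\leq\gamma$. For (b), the size bound is immediate. Let $p$ go left and $q$ go right. The collect of $p$ began before the second store of $q$ ended, as otherwise $p$ would have received a set with more than $\gamma$ elements. Therefore, the store of $p$ ended before the second collect of $q$ began, and $q$ received the set of $p$.

By induction on the depth, each set entering $\nu=(\alpha,\beta]$ has more than $\alpha$ elements, and $|S_\nu|\leq\beta$. Thus, all outputs at the same leaf are equal. For outputs at different leaves, apply (b) to the lowest common ancestor: The output on the left is contained in $S_\lambda$, and hence in the output on the right.

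Finally, a process can enter $(\alpha,\infty]$ only if $\alpha-b<h$. The values of $\alpha-b$ at the unbounded nodes are $0,1,2,4,\dots$, so it visits at most $\lceil\log h\rceil+1$ of them. It then enters a bounded node of length at most $h$, and visits at most $\lceil\log h\rceil$ further internal nodes. Each internal node costs at most two rounds.
\end{proof}

\subsection{Agreeing on durations}
\label{subsec:algorithm}

The algorithm below uses lattice agreement twice. The first call produces a chain of views, and the second a chain of sets of views, as in the usual description of the iterated barycentric subdivision~\cite{HKR13}. Process $p$ starts from a set $A_p$ of participants that contains $p$. Except in Section~\ref{subsec:mp}, we take $A_p=\{p\}$. The two calls and the iterations of Step~4 use disjoint tags.

\begin{enumerate}
\item Compute the view $V_p=\LA(A_p)$.
\item Compute the set of views $\cC_p=\LA(\{V_p\})$. Let $T_p$ be its largest member, and let $m_p=|T_p|$.
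\item For each $\ell\in[m_p]$, set $y_p(\ell)=1$ if $\cC_p$ contains a view of size $\ell$, and $y_p(\ell)=0$ otherwise.
\item Let $R_p=4\lceil\log m_p\rceil+4$. For $r=1,\dots,R_p$, perform a round with tag $r$, storing the vector $y_p$ together with all views known to $p$. Then, for each $\ell\in[m_p]$, replace $y_p(\ell)$ with the midpoint of the least and the greatest $\ell$-th entry among the returned vectors of length at least $\ell$.
\end{enumerate}
Let $\cV$ be the set of all views computed in Step~1 during the execution. It is a chain, so it has at most one member of each size. If $p$ finishes, its record consists of $T_p$ and the function $z_p(V)=y_p(|V|)$. Note that $p\in V_p\subseteq T_p$.

The length of $y_p$ is fixed before Step~4 begins. In other words, a process never joins the agreement on an entry midway, even if it learns of larger views. This gives both the convergence of the entries and condition (C1).

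\begin{lem}
\label{lem:ones}
If $p$ and $q$ complete Step~3 and $m_q\geq m_p$, then the initial value of $y_q(m_p)$ is $1$.
\end{lem}
\begin{proof}
The sets $\cC_p$ and $\cC_q$ are comparable. If $\cC_p\subseteq\cC_q$, then $T_p\in\cC_q$. If $\cC_q\subseteq\cC_p$, then $T_q\subseteq T_p$, so $m_q\geq m_p$ forces $T_p=T_q\in\cC_q$.
\end{proof}

\begin{lem}
\label{lem:halving}
Fix an execution and an index $\ell$ such that some process with $m_p\geq\ell$ completes Step~3. Let $I_0$ be the convex hull of the initial values of the $\ell$-th entries. There are closed intervals $I_0\supseteq I_1\supseteq\cdots$ such that $I_r$ has length at most $2^{-r}$ and contains the $\ell$-th entry of every vector obtained after $r$ iterations of Step~4.
\end{lem}
\begin{proof}
Suppose that $I_{r-1}=[\alpha,\beta]$ has been found. It contains all $\ell$-th entries stored with tag $r$. Let $Q$ be the set of processes $q$ with $m_q\geq\ell$ that complete iteration $r$. If $Q$ is empty, take $I_r=\{\alpha\}$. Otherwise, by Lemma~\ref{lem:common}, all members of $Q$ receive a common $\ell$-th entry $v$. The least $\ell$-th entry received by any of them lies in $[\alpha,v]$, and the greatest in $[v,\beta]$. Thus, we can take $I_r=[\frac{\alpha+v}{2},\frac{v+\beta}{2}]$.
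\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:records}]
Whenever $y_p(\ell)>0$, there is a view of size $\ell$ and $p$ knows it. This holds after Step~3, and it is preserved in Step~4 because a positive midpoint requires a positive entry, which is stored together with its view. Hence, each process that finishes knows its record.

Let $p$ and $q$ finish, with $T_p\subseteq T_q$. For $\ell=m_p$, Lemma~\ref{lem:ones} gives $I_0=\{1\}$ in Lemma~\ref{lem:halving}, which proves (C1). For any $\ell\in[m_p]$, the final values of $y_p(\ell)$ and $y_q(\ell)$ both lie in $I_{R_p}$, since $R_q\geq R_p$. As $2^{-R_p}\leq 1/(16m_p^4)$, this proves (C2).

There are at most $k$ identifiers and at most $k$ views. By Lemma~\ref{lem:LA} with $b=0$, each of Steps~1 and~2 takes at most $4\lceil\log k\rceil+2$ rounds, or else a single snapshot round. Step~4 takes at most $4\lceil\log k\rceil+4$ rounds.
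\end{proof}

\section{Windows}
\label{sec:windows}

We now define the rule of Theorem~\ref{thm:rounding}. Nothing in this section involves communication. Consider the trapezoid function
\[
\varphi(u)=\max\{0,\min\{1,2-2|u|\}\},
\]
which equals $1$ for $|u|\leq\frac12$ and vanishes for $|u|\geq1$. The \emph{windows} are its translates by the integers $w\in\N_0=\N\cup\{0\}$.

\begin{lem}
\label{lem:trapezoid}
For $W\subseteq\N_0$, let $\Phi_W(u)=\sum_{w\in W}\varphi(u-w)$. Then $\Phi_W(u)\leq2$ for all $u$, $\Phi_W(0)\leq1$, and $|\Phi_W(u)-\Phi_W(u')|\leq2|u-u'|$ for all $u,u'$.
\end{lem}
\begin{proof}
At most two integers $w$ satisfy $|u-w|<1$, and only one does if $u=0$. The function $u\mapsto\varphi(u-w)$ is continuous and piecewise linear. Its slope is $\pm2$ on $(w-1,w-\frac12)$ and $(w+\frac12,w+1)$, and zero on the other pieces. These intervals are pairwise disjoint as $w$ ranges over the integers, so all slopes of $\Phi_W$ lie in $\{-2,0,2\}$.
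\end{proof}

Given the record $(T_p,z_p)$, define the \emph{arrival time} of $i\in T_p$ according to $p$ by
\[
a_p(i)=2\sum_{\substack{V\in\cV,\ V\subseteq T_p\\ i\notin V}}z_p(V).
\]
The \emph{weight} of $i$ in the window $w\in\N_0$ is $x_p(w,i)=\varphi(a_p(i)-w)$. The window chosen by $p$ is $w_p=\lfloor a_p(p)+\frac12\rfloor$. Since $|a_p(p)-w_p|\leq\frac12$, we have
\begin{equation}
\label{eq:full}
x_p(w_p,p)=1.
\end{equation}
Let $\preceq$ be the lexicographic order on $\N_0\times\N$. The \emph{position} of $p$ is
\[
L_p=\sum_{\substack{(w,i)\in\N_0\times T_p\\ (w,i)\preceq(w_p,p)}}x_p(w,i).
\]
Finally, consider the increasing sequence of marks $\theta_j=j-1+\frac1j$ for $j\in\N$, and set
\[
\name(p)=\max\{j\in\N:\theta_j\leq L_p\}.
\]
This is well defined, as $L_p\geq1=\theta_1$ by~\eqref{eq:full}. Views with $z_p(V)=0$ play no part, so a process that knows its record can compute its name.

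\begin{example}
Let $\cV=\{\{2\},\{1,2\}\}$, and suppose that both processes have $T_p=\{1,2\}$ and assign the same duration $z$ to $\{2\}$. Process $2$ arrives at time $0$, and process $1$ at time $2z$. For $z\leq\frac12$, the names are as follows.
\[
\begin{array}{c|cccc}
z & [0,\frac14) & [\frac14,\frac38] & (\frac38,\frac5{12}] & (\frac5{12},\frac12]\\[3pt]
\hline
(\name(1),\name(2)) & (1,2) & (3,2) & (3,1) & (2,1)
\end{array}
\]
As $z$ grows, the processes exchange the names $1$ and $2$ by way of the spare name $3$. A name is always vacated some time before it is taken again, so slightly different estimates of $z$ cause no collision.
\end{example}

\begin{lem}
\label{lem:range}
We have $\name(p)\leq2|T_p|-\min_{V\in\cV}|V|$.
\end{lem}
\begin{proof}
Let $V_0$ be the smallest member of $\cV$. Each $i\in V_0$ belongs to all views, so $a_p(i)=0$. By Lemma~\ref{lem:trapezoid}, the members of $V_0$ contribute at most $1$ each to $L_p$, and the other members of $T_p$ at most $2$ each. Hence, $\name(p)-1<\theta_{\name(p)}\leq L_p\leq2|T_p|-|V_0|$. The claim follows since both ends are integers.
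\end{proof}

The next lemma shows that positions are almost one unit apart, although each is computed from a different record.

\begin{lem}
\label{lem:gap}
Let $p\neq q$ have records in a coherent family, with $(w_p,p)\preceq(w_q,q)$, and let $m=\min\{|T_p|,|T_q|\}$. Then
\[
L_q-L_p\geq1-\frac1{4m^2}.
\]
\end{lem}
\begin{proof}
Let $T$ be the smaller of the two sets $T_p$ and $T_q$, so that $|T|=m$. If $i\in T$, every view that misses $i$ is a proper subset of $T$, and there are fewer than $m$ such views. Thus, (C2) yields
\begin{equation}
\label{eq:close}
|a_p(i)-a_q(i)|\leq\frac{2m}{16m^4}=\frac1{8m^3}\qquad\text{for each }i\in T.
\end{equation}

We next show that the processes outside $T$ do not contribute to $L_p$. Suppose that $i\in T_p\setminus T$. In this case, $T=T_q$, and in particular $q\in T$. Every view that misses $q$ is a proper subset of $T$, so it also misses $i$. In addition, the view $T$ misses $i$, and $z_p(T)=1$ by (C1). Using~\eqref{eq:close} for the element $q$, we find
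\[
a_p(i)\geq a_p(q)+2\geq a_q(q)-\tfrac18+2\geq w_q-\tfrac12-\tfrac18+2>w_q+1.
\]
As $w_p\leq w_q$, it follows that $x_p(w,i)=0$ for all $w\leq w_p$, as claimed.

For $i\in T$, let $W_i=\{w\in\N_0:(w,i)\preceq(w_p,p)\}$. By the previous paragraph, Lemma~\ref{lem:trapezoid}, and~\eqref{eq:close},
\[
L_p=\sum_{i\in T}\Phi_{W_i}(a_p(i))
\leq\sum_{i\in T}\Phi_{W_i}(a_q(i))+m\cdot2\cdot\frac1{8m^3}
=\sum_{i\in T}\sum_{w\in W_i}x_q(w,i)+\frac1{4m^2}.
\]
Every pair $(w,i)$ in the last sum has $i\in T_q$ and strictly precedes $(w_q,q)$. All weights are nonnegative, and $x_q(w_q,q)=1$ by~\eqref{eq:full}. Hence, that sum is at most $L_q-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
The bound on the names is Lemma~\ref{lem:range}. Suppose that $\name(p)=\name(q)=j$ for some $p\neq q$. We may assume that $(w_p,p)\preceq(w_q,q)$. Let $m=\min\{|T_p|,|T_q|\}$. Applying Lemma~\ref{lem:range} to the process with the smaller set gives $j\leq2m-1$, so $j(j+1)<4m^2$. Both positions lie in $[\theta_j,\theta_{j+1})$. Therefore,
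\[
L_q-L_p<\theta_{j+1}-\theta_j=1-\frac1{j(j+1)}<1-\frac1{4m^2},
\]
which contradicts Lemma~\ref{lem:gap}.
\end{proof}

\section{Sliding executions}
\label{sec:lower}

In this section we work in the register model of Section~\ref{sec:prelim}. As in~\cite{CHT99}, we keep two processes in states that differ only by a shift of the identifiers. Ramsey's theorem removes the need to assume that the algorithm is comparison-based, as in~\cite{FL87}.

\begin{prop*}[Proposition~\ref{prop:lower} restated]
Let $r\geq 0$. No renaming algorithm for identifiers in $\N$ uses finitely many names and decides within $r$ rounds in all executions with at most $5^r+1$ participants.
\end{prop*}
\begin{proof}
Suppose that such an algorithm exists. We may assume that every process decides after exactly $r$ rounds, since a process that decides earlier can go on storing dummy values, which the others ignore.

\smallskip
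\noindent\emph{Parameters.}
For an integer $u\geq0$, let $J(u)=\{-u,\dots,u+1\}$. For $0\leq j\leq r$, set
\[
b_j=\frac{5^{r-j}-1}{2},\qquad B_j=J(b_j).
\]
Thus, $B_0\supseteq B_1\supseteq\dots\supseteq B_r=\{0,1\}$ and $|B_0|=5^r+1$. For $1\leq i\leq r$ and $i-1\leq j\leq r$, set
\[
u_{i,j}=b_i+\sum_{h=i}^{j}(2b_h+1).
\]
Since $\sum_{h=i}^r5^{r-h}\leq2\cdot5^{r-i}=b_{i-1}-b_i$, we have
\begin{equation}
\label{eq:nested}
B_i=J(u_{i,i-1})\subseteq J(u_{i,i})\subseteq\dots\subseteq J(u_{i,r})\subseteq B_{i-1}.
\end{equation}
For $1\leq i\leq j\leq r$, let $e_{i,j}=u_{i,j}-b_j=u_{i,j-1}+b_j+1$. If $x\in B_j$, then $-b_j\leq x\leq b_j+1$, and the two expressions for $e_{i,j}$ give
\begin{equation}
\label{eq:window}
J(u_{i,j-1})\subseteq\{y\in\Z:|x-y|\leq e_{i,j}\}\subseteq J(u_{i,j}).
\end{equation}

\smallskip
\noindent\emph{The schedule.}
Given an injection $f:\Z\to\N$, place a process with identifier $f(x)$ at each point $x\in B_0$. In this proof we refer to processes by their points. The execution has $r$ phases and maintains the following invariant. After phase $j$, for each $i\leq j$, the $i$-th store has been performed by exactly the processes in $J(u_{i,j})$, and the $i$-th collect by exactly those in $B_i$. No other operation has been performed.

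In phase $j$, the processes in $B_j=J(u_{j,j-1})$ first perform their $j$-th stores. They then perform their $j$-th collects together, all reading one register before any of them moves to the next. The other processes act as follows. Suppose that the next register belongs to a process
\[
y\in J(u_{i,j})\setminus J(u_{i,j-1})\qquad\text{for some }i\leq j.
\]
By~\eqref{eq:nested}, $y\in B_{i-1}\setminus B_i$. Hence, $i$ is determined by $y$, the process $y$ is not collecting, and its next operation is its $i$-th store. We let the processes $x\in B_j$ with $|x-y|>e_{i,j}$ read the register first. Then $y$ performs its $i$-th store, and then the remaining members of $B_j$ read the register. No other stores take place in this phase.

The invariant is preserved. Moreover, by~\eqref{eq:window}, the $j$-th collect of $x\in B_j$ returns exactly
\begin{equation}
\label{eq:pattern}
\text{the $i$-th value of $x+d$, for all $i\leq j$ and $|d|\leq e_{i,j}$.}
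\end{equation}

\smallskip
\noindent\emph{The identifiers.}
Let $D_0=0$ and $D_j=D_{j-1}+\max_{i\leq j}e_{i,j}$. We claim that the state of $x\in B_j$ after $j$ rounds is a function of the tuple $(f(x-D_j),\dots,f(x+D_j))$, and that this function does not depend on $x$ or $f$. For $j=0$, the state is determined by $f(x)$. For $j\geq1$, it is determined by the previous state of $x$ and by the values in~\eqref{eq:pattern}. The $i$-th value of $x+d$ is determined by the state of $x+d$ after $i-1$ rounds, and $x+d\in B_{i-1}$ by~\eqref{eq:nested} and~\eqref{eq:window}. The claim follows by induction, since $|d|+D_{i-1}\leq D_j$.

Let $D=D_r$. By the claim, there is a function $F$ such that the name of $x\in\{0,1\}$ is $F(f(x-D),\dots,f(x+D))$. Restricted to increasing tuples, $F$ colours the $(2D+1)$-element subsets of $\N$ with finitely many colours. By Ramsey's theorem, there are $2D+2$ integers all of whose $(2D+1)$-element subsets have the same colour. Choose $f$ so that $f(-D)<\dots<f(D+1)$ are these integers. Then the processes $0$ and $1$ decide on the same name, a contradiction.
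\end{proof}

\begin{rem}
One call to lattice agreement solves renaming with $k(k+1)/2$ names, as a process is determined by the size of its view and its rank within that view. Hence, Proposition~\ref{prop:lower} also shows that the logarithmic bound in Lemma~\ref{lem:LA} is optimal for unbounded identifiers. For the same reason, the argument cannot give a lower bound for snapshot rounds.
\end{rem}

\section{Messages and registers}
\label{sec:models}

\subsection{Message passing}
\label{subsec:mp}

Here, $n$ processes that know $n$ and $t$ are joined pairwise by reliable asynchronous channels. A process can tell its channels apart, but it does not initially know the identifiers of the others. At most $t<n/2$ processes crash, and the others keep answering messages after they decide. Time is measured in the usual way: The non-faulty processes start at time $0$, and each message between them is delivered within one unit. A message sent to all processes is also delivered to its sender.

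\begin{proof}[Proof of Theorem~\ref{thm:mp}]
We simulate rounds by quorums, as in~\cite{ABD95}. To store a value, a process sends it to all processes, which keep it, and waits for $n-t$ acknowledgements. To collect, it asks all processes for the values they keep, and returns the union of the first $n-t$ answers. Any two sets of $n-t$ processes intersect, so (P) holds. A round takes at most four units of time and $O(n)$ messages.

Initially, each process $p$ sends its identifier to all processes and waits for $n-t$ identifiers. Let $A_p$ consist of these and $p$ itself. We run the algorithm of Section~\ref{subsec:algorithm} with these inputs. In Step~1, we apply Lemma~\ref{lem:LA} with $b=n-t-1$, so that $h\leq t+1$. All views have between $n-t$ and $n$ elements, so there are at most $t+1$ of them. In Step~2, we apply Lemma~\ref{lem:LA} with $b=0$, and again $h\leq t+1$. Both steps thus take $O(\log(t+2))$ rounds. If $n\leq4t^2$, the same is true of Step~4, and the records are coherent by the proof of Proposition~\ref{prop:records}.

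If $n>4t^2$, we replace Step~4 with $16$ iterations of a faster averaging rule, in the style of~\cite{DLPSW86}. In iteration $r$, process $p$ sends $r$, the vector $y_p$, and the views it knows to all processes. For each pair $(r,\ell)$, every process permanently saves the first $\ell$-th entry that it receives in a message of iteration $r$, along with the view of size $\ell$ if this entry is positive. It answers $p$ with what it has saved for $(r,1),\dots,(r,m_p)$. Process $p$ waits for $n-t$ answers, and replaces each $y_p(\ell)$ with the mean of the $n-t$ corresponding entries.

Fix $r$ and $\ell$, and suppose that the $\ell$-th entries sent in iteration $r$ lie in an interval of length $\delta$. Then so do the saved entries, and so do their means. Each process saves a single entry for $(r,\ell)$, and two sets of $n-t$ processes share all but at most $t$ of their members. Hence, any two means differ by at most $\rho\delta$, where $\rho=t/(n-t)$. Since $t<\sqrt n/2$, we have $\rho\leq n^{-1/2}$. After $16$ iterations, the $\ell$-th entries differ by at most
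\[
\rho^{16}\leq\frac1{16n^4}.
\]
(For $n\geq2$, this follows from $n^4\geq16$; for $n=1$, we have $\rho=0$.) This proves (C2). Condition (C1) follows from Lemma~\ref{lem:ones}, as a mean of ones is $1$. Each process knows its record, since every positive entry comes with its view.

In both cases, the processes obtain a coherent family of records in $O(\log(t+2))$ time and with $O(n^2\log(t+2))$ messages. By Theorem~\ref{thm:rounding}, the names are distinct and at most $2n-(n-t)=n+t$.
\end{proof}

\subsection{Read/write registers}

We use the following result of Aspnes, Attiya, Censor-Hillel, and Ellen, in which registers are multi-writer and may hold values of arbitrary size.

\begin{thm}[\cite{AACE15}]
\label{thm:AACE}
For $N$ processes and at most $b$ updates, there is a wait-free linearisable snapshot object built from read/write registers in which an update takes $O(\log^2b\,\log N)$ steps and a scan takes $O(\log b)$ steps.
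\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:registers}]
Take $4\lceil\log N\rceil+6$ objects from Theorem~\ref{thm:AACE}, each with $b=N$ and with one component for each possible identifier. To perform its $j$-th round, process $p$ updates its component of the $j$-th object and then scans that object. By linearisability, these are snapshot rounds, and each takes $O(\log^3N)$ steps. The result follows from Theorem~\ref{thm:main}(i).
\end{proof}

\end{document}
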